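\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[2]{\medskip\noindent{\sc Step #1.} \emph{#2}}

\begin{document}
\title{\bf On the inviscid limit of the Reynolds averaged equations and anomalous dissipation for generic steady forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional Navier--Stokes equations, on the torus or in a bounded Lipschitz domain, with a force that depends neither on time nor on the viscosity. We prove that for a Baire-generic force in $L^2$ there are steady solutions which converge strongly in $L^2$ along a vanishing sequence of viscosities, while their dissipation tends to a positive limit. The limiting dissipation rates of one such force are dense in $[0,\infty)$.

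We also determine the closure of the set of limiting mean flows. It is exactly the half-space of fields on which the force does non-negative work. Hence the dissipativity of the Reynolds stress is the only closed constraint on the mean flow that survives in the inviscid limit.
\end{abstract}

\section{Introduction}
We study the incompressible Navier--Stokes equations
\begin{equation}\label{NSE}
v_t+(v\cdot\nabla)v-\nu\Delta v+\nabla p=f(x),\qquad \dv v=0\qquad\text{in }(0,\infty)\times\Omega .
\end{equation}
Here $\Omega$ is either $\T^3=\R^3/\Z^3$, with fields of zero mean, or a bounded Lipschitz domain of $\R^3$, with $v=0$ on $\p\Omega$. Berselli and Lewandowski \cite{BL}, following Foias \cite{Fo}, proved that the long-time averages $\bar v$ of Leray--Hopf solutions solve the Reynolds equations, and that for a steady force the Reynolds stress is dissipative. The underlying inequality is
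\begin{equation}\label{diss}
0\le\varepsilon:=\nu\,\overline{\|\nabla v\|^2}\le (f,\bar v).
\end{equation}
These results concern a fixed viscosity. Turbulence modeling is about $\nu\to0$ with $f$ fixed, and two questions arise.

\smallskip
\noindent i) Can the kinetic energy stay bounded while $\varepsilon$ stays away from zero? This is the zeroth law of turbulence.

\smallskip
\noindent ii) Which mean flows occur in the limit? Does any constraint survive besides $(f,\bar v)\ge0$?

\smallskip
Doering and Foias \cite{DF} proved on the torus that $\varepsilon\le c_1\nu\,\mathcal U^2+c_2\,\mathcal U^3$, where $\mathcal U^2=\overline{\|v\|^2}$ and the constants depend only on the shape of $f$. The natural class of forces for such a bound is $L^2$, see \cite{CDP}. A positive answer to i) means that the cubic term is attained. Constantin, Tarfulea and Vicol \cite{CTV} list as open even the existence of bounded sequences of steady solutions.

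Anomalous dissipation on a finite time interval was obtained by Bru\`e and De~Lellis \cite{BD}, and refined in \cite{BCCDS,CP}. Johansson and Sorella \cite{JS} obtained it with time-independent forces. Cheskidov \cite{Ch} treated long-time averages with time-periodic forces. In these works the forces vary with $\nu$ and are designed together with the solutions.

Here we answer both questions for a \emph{generic} steady force in $L^2$. Theorem~\ref{T1} gives anomalous dissipation with strong convergence of the velocities. Theorem~\ref{T2} is a converse of \eqref{diss}. The results have three limitations. The forces are only square integrable, and nothing is claimed for a prescribed smooth force. The viscosity tends to zero along a sequence that depends on the force. We construct particular solutions and do not claim that they are stable.

Steady solutions generically persist under small changes of the force, as in Foias and Temam \cite{FT}. The main task is therefore to construct smooth approximate solutions whose error is small \emph{strongly in $L^2$}. Convex integration for the Euler equations \cite{DS,CS}, from which we borrow the idea of removing a Reynolds stress by iteration, makes the error small only in negative norms. We use instead two ingredients. The first is a family of smooth flows which transmits any prescribed stress, as a rigid body would. The second is a family of thin pipes drilled through this body, in which the fluid loses energy as in a Borda--Carnot diffuser.

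Several known devices enter the proof: Maxwell's stress functions, concentration on lines as in Mikado flows \cite{DaS}, the lift-up effect \cite{EP}, the mean stress of vortices at the viscous scale \cite{HL}, extension operators in perforated domains \cite{OSY}, and deformation of currents onto a grid \cite{FF}.

\medskip
\noindent\textbf{Plan of the paper.} The results are stated in Sec.~\ref{S2}. Sec.~\ref{S3} contains preliminary lemmas and the class of solutions of the Reynolds equations on which we iterate. The two ingredients are built in Sec.~\ref{S4} and Sec.~\ref{S5}. The proofs are completed in Sec.~\ref{S6}.

\section{Main results}\label{S2}
\subsection{On the class of forces}
Let $\mathcal V$ be the space of smooth solenoidal fields with compact support in $\Omega$, of zero mean if $\Omega=\T^3$. Let $H$ and $V$ be its closures in $L^2$ and $H^1$, and let $P$ be the orthogonal projection onto $H$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2$, and $\|\cdot\|_1$ for the norm of $L^1$. With $D\varphi$ the symmetric gradient, set
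\[
H_*:=\{f\in H:\ (f,\varphi)=0\text{ for all }\varphi\in H\text{ with }D\varphi=0\}.
\]
Then $H_*=H$ unless $\Omega$ is a body of revolution. In that case we require that $f$ exert no torque about the axes of symmetry.

The map $F_\nu(u):=P(-\nu\Delta u+(u\cdot\nabla)u)$ extends from $\mathcal V$ to a smooth map $V\to V'$. A \emph{steady solution} is a field $u\in V$ with $F_\nu(u)=f$. It is a Leray--Hopf solution of \eqref{NSE}, it is its own long-time average, and it satisfies
\begin{equation}\label{en}
\nu\|\nabla u\|^2=(f,u).
\end{equation}

\subsection{Inviscid limits}
Fix any set of viscosities accumulating at $0$. All viscosities below are taken from it. Let $\mathcal L(f)$ be the set of strong limits in $H$ of steady solutions with force $f$ and viscosities $\nu_n\to0$. Its elements are weak solutions of the steady Euler equations with force $f$.

\begin{theorem}\label{T1}
There is a residual set $\mathcal G\subset H_*$ with the following property. For every $f\in\mathcal G$ and all $0\le a<b$ there are $\nu_n\to0$, steady solutions $u_n$ of $F_{\nu_n}(u_n)=f$, and $U\in H$ such that
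\[
u_n\to U\ \text{ strongly in }L^2,\qquad \lim_{n\to\infty}\nu_n\|\nabla u_n\|^2=(f,U)\in(a,b).
\]
\end{theorem}

In particular, the cubic scaling of the Doering--Foias bound is attained for a generic shape of the force.

Next, let $\mathcal M(f)$ be the set of weak limits in $H$, as $\nu_n\to0$, of long-time averages of Leray--Hopf solutions whose mean energies are bounded.

\begin{theorem}\label{T2}
The set $\mathcal G$ can be chosen so that, for every $f\in\mathcal G$, the closure of $\mathcal M(f)$ in the norm of $H$ is
\[
\{U\in H:\ (f,U)\ge0\}.
\]
More precisely, for every $U$ in a dense subset of this half-space:
\begin{enumerate}[i)]
\item $U$ is the weak limit of a sequence in $\mathcal L(f)$;
\item there are steady solutions $u_n\rightharpoonup U$ with $\nu_n\to0$ and $\nu_n\|\nabla u_n\|^2\to(f,U)$;
\item the ensemble averages $\frac1n\sum_{k\le n}u_k$ converge strongly to $U$, and there is a positive semi-definite matrix-valued measure $R$ such that
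\[
\dv(U\otimes U+R)+\nabla p=f\quad\text{in }\mathcal D'(\Omega).
\]
\end{enumerate}
\end{theorem}

\section{The steady equations and dissipative states}\label{S3}
\subsection{Functional setting}
Let $\mathcal S$ be the space of smooth symmetric tensor fields with compact support in $\Omega$. Then $P\dv\mathcal S\subset H_*$, and in particular $F_\nu(\mathcal V)\subset H_*$. We write $\|\cdot\|_{-2}$ for the norm of $H^{-2}(\R^3)$ or $H^{-2}(\T^3)$. A sequence of measures on $\overline\Omega$ that converges weakly-$*$ also converges in this norm.

\begin{lemma}\label{korn}
Let $K\subset\Omega$ be compact. For all $g\in H_*$ and $\delta>0$ there is $\sigma\in\mathcal S$ with
\[
\|P\dv\sigma-g\|<\delta,\qquad \|\sigma\|+\|\dv\sigma\|_{L^2(K)}\le C_K\|g\|.
\]
\end{lemma}
\begin{proof}
We may assume $\delta\le\|g\|$. The space $H_*$ contains no non-zero rigid motion, so Korn's inequality and compactness give $\|\varphi\|\le C\|D\varphi\|$ on $H_*$. The convex set $\{P\dv\sigma:\|\sigma\|\le C\|g\|\}$ has support function $C\|g\|\,\|D\varphi\|\ge(g,\varphi)$. Hence its closure contains $g$.

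For such a $\sigma$, write $\dv\sigma=P\dv\sigma+\nabla\pi$. The function $\pi$ is smooth in $\Omega$, and Ne\v cas' inequality gives $\|\pi\|\le C\|g\|$. Now replace $\sigma$ by $\sigma-\chi\pi I$, where $\chi$ is a fixed cutoff equal to $1$ near $K$.
\end{proof}

\begin{lemma}\label{persist}
Let $u\in\mathcal V$ and $\nu,\delta>0$, and let $\mathcal O\subset H_*$ be a neighborhood of $F_\nu(u)$. There is a non-empty open set $\mathcal O'\subset\mathcal O$ such that every $f\in\mathcal O'$ has a steady solution $u_f$ of viscosity $\nu$ with $\|u_f-u\|<\delta$.
\end{lemma}
\begin{proof}
We have $F_\nu'(tu)=\nu A+tK$, where $A:V\to V'$ is the Stokes isomorphism and $K$ is compact. This operator is invertible for all but countably many $t$. Also $F_\nu(tu)\to F_\nu(u)$ in $H_*$ as $t\to1$. Apply the inverse function theorem at $tu$ for a suitable $t$ near $1$.
\end{proof}

\subsection{Tubes and states}
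A \emph{tube} consists of a smooth embedding $X:\T\times Q\to\Omega$, with $\T=\R/\Z$ and $Q$ a closed square, and a smooth solenoidal field $W$ on its image which is a positive multiple of $\p_sX$ at each point. The curves $X(\cdot,\xi)$ are the streamlines and $\xi\in Q$ is their label. On $\T^3$ we require the streamlines to be contractible. Extended by zero, $W$ belongs to $H$, and we call it a \emph{tube flow}.

We say that $u\in\mathcal V$ is \emph{tubular} if almost every point of $\{u\ne0\}$ is interior to a tube with $W=u$. Finitely many disjoint tubes then carry all but an arbitrarily small part of $\|u\|^2$. Indeed, take finitely many tubes covering most of $\{u\ne0\}$, remove from each the streamlines of the preceding ones, and fill most of the remaining open set of labels with disjoint closed squares.

\begin{definition}
A \emph{state} is a finite family of disjoint tubes together with $\Sigma\in\mathcal S$ such that
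\begin{equation}\label{drag}
d:=W\cdot\dv(\Sigma-W\otimes W)>0\quad\text{on every tube}.
\end{equation}
Its \emph{velocity} $U$ is the sum of the tube flows. Its \emph{force} is $P\dv\Sigma$, and its \emph{defect} is $\|\Sigma-U\otimes U\|_1$.
\end{definition}
Thus $U$ solves the inviscid Reynolds equations with stress $\Sigma-U\otimes U$, and \eqref{drag} says that this stress brakes the mean flow at every point.

\section{Stresses transmitted by smooth steady flows}\label{S4}
\begin{proposition}\label{static}
There is an absolute constant $C_1$ with the following property. For all $\sigma\in\mathcal S$, $\delta>0$ and every neighborhood $O$ of $\supp\sigma$, there is a tubular $u\in\mathcal V$ supported in $O$ with
\[
\|P\dv(u\otimes u-\sigma)\|<\delta,\qquad\|u\|^2\le C_1\|\sigma\|_1+\delta .
\]
\end{proposition}
We prove this first for axial stresses, then for planar ones, and then in general. In this section $x=(x',z)$ with $x'\in\R^2$. On $\T^3$ all frequencies are chosen compatible with the period. The fields constructed have contractible closed streamlines, and hence zero mean.

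We shall use the following remark. Any $b\in C_c^\infty$ is an $H^1$-limit of functions $A_+^2-A_-^2$, where $A_\pm\in C_c^\infty$ have disjoint supports and $A_\pm^2\le|b|$. It suffices to take $b\,\theta(b/\eta)^2$ with $\eta\to0$, where $0\le\theta\le1$ vanishes near $0$ and equals $1$ outside $[-1,1]$.

\subsection{Axial stresses}
\begin{lemma}\label{axial}
Proposition~\ref{static} holds for $\sigma=b\,e_3\otimes e_3$. On $\T^3$ we assume here that $b$ vanishes near $\{z=0\}$.
\end{lemma}
\begin{proof}
By the remark it suffices to treat $b=\pm A^2$.

If $b=A^2$, take $u=\nabla\psi\times e_2$ with $\psi=\sqrt2N^{-1}A\sin Nx_1$. Then
\[
(u\cdot\nabla)u=2AA_z(\cos^2Nx_1+\sin^2Nx_1)\,e_3+O(N^{-1})=\p_zb\,e_3+O(N^{-1}),
\]
and $\|u\|^2\to\|b\|_1$. Sard's theorem, applied to $(\psi,x_2)$ on $\{\psi\ne0\}$, shows that $u$ is tubular.

If $b=-A^2$, cover most of the projection of $\supp b$ by small disjoint discs with centers $x'_j$ and radii $r_j$. Take $\varrho\in C_c^\infty(1-\eta,1)$ with $\int\varrho^2\,dt/t=1$. In polar coordinates about $x_j'$ set
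\[
u=A(x_j',z)\varrho(r/r_j)e_\theta,\qquad p=b(x_j',z)\int_{r/r_j}^\infty\varrho^2\,\frac{dt}t .
\]
Then $(u\cdot\nabla)u+\nabla p=\p_zp\,e_3$. As the covering is refined and $\eta\to0$, this tends to $\p_zb\,e_3$ in $L^2$, and $\|u\|^2\le2\|b\|_1+o(1)$.
\end{proof}

\subsection{Planar stresses}
Let $\chi_\eta(t)$ be a fixed smooth function of $\log|t|/\log\eta$, equal to $0$ for $|t|\le\eta^2$ and to $1$ for $|t|\ge\eta$. Then $|\chi_\eta^{(j)}|\le C_j|t|^{-j}/|\log\eta|$ for $j\ge1$, and $\nabla\chi_\eta(|x'|)\to0$ in $L^2(\R^2)$.

\begin{lemma}\label{planar}
Proposition~\ref{static} holds if $\sigma e_3=0$.
\end{lemma}
\begin{proof}
No $z$-derivative occurs in $\dv\sigma$. On $\T^3$ we may therefore assume that $\sigma$ vanishes near $\{z=0\}$.

\step1{Decomposition into loops.}
Let $\gamma=\p E$ be a smooth Jordan curve in $\R^2$ with unit tangent $\tau$. Let $k$ be a smooth extension of its curvature $\kappa$, taken with respect to the inner normal. The measure $M_\gamma=\tau\otimes\tau\,ds-k1_EI_2$ satisfies
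\[
\dv M_\gamma=-1_E\nabla k\in L^2(\R^2).
\]
Let $\Gamma_1,\dots,\Gamma_4$ be the rotations of a fixed non-circular ellipse by multiples of $\pi/4$. The trace-free parts of the matrices $\int M_{\Gamma_l}$ form a basis of the trace-free symmetric matrices, together with its negative. By the remark above, up to an error small in $H^1$,
\[
\sigma=\pi I_2+\sum_la_l^2\int M_{\Gamma_l},\qquad \|\pi\|_1+\sum_l\|a_l\|^2\le C\|\sigma\|_1,
\]
where $\pi$ and $a_l$ are smooth and supported in $\supp\sigma$.

On $r\Gamma_l$ use the extension $r^{-1}k(\cdot/r)$. As $r\to0$, the convolution in $x'$ of $a_l^2$ with $r^{-1}M_{r\Gamma_l}$ tends to $a_l^2\int M_{\Gamma_l}$ in $C^1$. Its divergence is a convolution with an $L^2$ function, so it is an $L^2$-limit of Riemann sums. We obtain small ellipses $\gamma_j=\p E_j$, extensions $k_j$ and functions $A_j(z)\in C_c^\infty$, for $1\le j\le K$ with $K\ge2$, such that
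\begin{equation}\label{loops}
\begin{gathered}
\Big\|\dv\sigma-\nabla'\pi+\sum_jA_j^21_{E_j}\nabla'k_j\Big\|<\delta,\\
\|\pi\|_1+\sum_j\|A_j\|^2_{L^2(dz)}\big(|\gamma_j|+\|k_j\|_{L^1(E_j)}\big)<C\|\sigma\|_1+\delta .
\end{gathered}
\end{equation}
For generic sample points, the ellipses meet transversally.

\step2{Straightening at the crossings.}
At a crossing point write each curve through it as a graph $x_2=\phi(x_1)$ over its tangent line, and replace $\phi$ by $\chi_\eta\phi$. For small $\eta$ the crossing points are unchanged and remain transversal.

On the new curve let $e(x_1)$ be the new curvature minus $\chi_\eta(|x'|)k$. It is supported in $\eta^2\le|x_1|\le\eta$. Since $\phi(0)=\phi'(0)=0$, we have $|e|+|x_1e'|\le C/|\log\eta|$. Fix $\theta\in C_c^\infty(-1,1)$ equal to $1$ near $0$. The function
\[
\chi_\eta(|x'|)k+e(x_1)\theta(x_2/x_1)
\]
extends the new curvature, and it tends to $k$ in $H^1$ as $\eta\to0$. Hence we may assume that \eqref{loops} holds and that the curves are straight near all crossing points.

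\step3{Thin jets.}
Let $n_j$ be the signed distance to $\gamma_j$, positive inside, and let $h>0$ be small. Take $\varrho\in C_c^\infty(-1,1)$ with $\int\varrho^2=1$. Let $0\le\zeta\le1$ be smooth and $1$-periodic, zero near $\Z$, and equal to $1$ outside a fraction $h^2$ of each period. With $\tau$ extended along the normals, set
\[
u_j=A_j(z)\,\zeta(z/h)\,h^{-1/2}\varrho(n_j/h)\,\tau,\qquad
p_j=-A_j^2k_j\int_{-\infty}^{n_j/h}\varrho^2 .
\]
The field $u_j$ is solenoidal, and
\[
(u_j\cdot\nabla)u_j+\nabla'p_j=-A_j^2\nabla'k_j\int_{-\infty}^{n_j/h}\varrho^2
+\frac{A_j^2\varrho^2}{h}\Big(\frac{\zeta^2\kappa}{1-\kappa n_j}-k_j\Big)\nabla n_j .
\]
The last term is supported on a set of volume $O(h)$. It is $O(1)$ where $\zeta=1$, and it is $O(h^{-1})$ on the remaining volume $O(h^3)$. Thus the right-hand side tends to $-A_j^21_{E_j}\nabla'k_j$ in $L^2$.

We now make the supports disjoint. On a straight piece of $\gamma_j$ around a crossing, use Cartesian coordinates $(s,n,z)$, so that $u_j=q(n,z)\p_s$. Choose a smooth $\alpha(s)\in[1/K,1]$, independent of $h$, equal to $1$ near the ends of the piece and to $1/K$ near the crossing. In each band $mh<z<(m+1)h$ define
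\[
\Phi_s(n,z)=\Big(\frac n\alpha,\ mh+\alpha(z-mh)+(1-\alpha)\frac{j-1}{K-1}\,h\Big).
\]
Push $u_j$ forward by the volume-preserving map $(s,n,z)\mapsto(s,\Phi_s(n,z))$. The new field is smooth and solenoidal, and its streamlines are still closed. Its acceleration is $q^2\p_s^2\Phi_s=O(1)$, on a volume $O(h)$.

Near the crossing, $u_j$ now lies in the $j$-th of $K$ disjoint sub-bands of each band. So the $u_j$ have disjoint supports for small $h$. For $u=\sum u_j$ and $p=\pi+\sum p_j$ we obtain
\[
\|(u\cdot\nabla)u+\nabla'p-\dv\sigma\|<\delta,\qquad \|u\|^2+\|p\|_1\le C\|\sigma\|_1+\delta .
\]

\step4{The vertical pressure gradient.}
The projection of $\supp u$ on the $x'$-plane has area $O(h)$, while $\p_zp$ is bounded uniformly in $h$. Let $\theta(x')$ be a cutoff which vanishes near this projection and equals $1$ outside an area $O(h)$. Apply Lemma~\ref{axial} to $b=-\theta p$, with support disjoint from $\supp u$. Adding the resulting field to $u$ cancels $\p_zp\,e_3$ up to an error $O(h^{1/2})$.
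\end{proof}

\subsection{Proof of Proposition~\ref{static}}
We reduce $\sigma$ to a pressure plus three planar stresses with disjoint supports. Each operation keeps the support inside $\supp\sigma$ and changes $\dv\sigma$ arbitrarily little in $L^2$. It multiplies $\|\sigma\|_1$ at most by an absolute constant, up to an arbitrarily small error.

\step1{Separating the off-diagonal entries.}
For $i<j$ and any function $\Phi$, the tensor
\begin{equation}\label{max}
\p_j^2\Phi\;e_i\otimes e_i+\p_i^2\Phi\;e_j\otimes e_j-\p_i\p_j\Phi\,(e_i\otimes e_j+e_j\otimes e_i)
\end{equation}
is divergence free. Fix three smooth $1$-periodic functions $\rho_{ij}$ of mean one with disjoint supports. Let $G_m$ be the $m$-th periodic primitive of $1-\rho_{ij}$ with zero mean. Put $\vartheta=\lambda(x_1+x_2+x_3)$ and
\[
\Phi=\lambda^{-2}\sigma_{ij}G_2(\vartheta)-\lambda^{-3}(\p_i\sigma_{ij}+\p_j\sigma_{ij})G_3(\vartheta).
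\]
Then $\p_i\p_j\Phi=\sigma_{ij}(1-\rho_{ij}(\vartheta))$, up to a remainder which is $O(\lambda^{-1})$ in $C^1$. Add the three tensors \eqref{max} to $\sigma$ and discard the remainders. The new entries $\sigma_{23},\sigma_{13},\sigma_{12}$ have disjoint supports $K_1,K_2,K_3$. The diagonal entries have changed by at most $C|\sigma|+O(\lambda^{-1})$.

\step2{Cutting.}
Take a fine cubic grid. For $i=1,2$, let $E_i$ be the union of the closed cubes that meet $K_i$, and let $E_3$ be the rest. Then $E_1\cap E_2=\emptyset$ and $K_i\subset\operatorname{int}E_i$ for $i=1,2,3$. So $\sigma$ is diagonal near $\mathcal F=\p E_1\cup\p E_2$.

Multiplying by the cutoffs $\chi_\eta$ of the distances to the grid lines, we make $\sigma$ vanish near these lines. On each face of $\mathcal F$, say in the plane $\{x_i=c\}$, subtract
\[
\theta\big((x_i-c)/h\big)(\sigma-\sigma_{ii}I),
\]
where $\theta\in C_c^\infty(-1,1)$ equals $1$ near $0$. The $i$-th column of this tensor vanishes. Its divergence is therefore bounded, and it is supported on a volume $O(h)$.

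Now $\sigma$ is a multiple of $I$ near $\mathcal F$. The function $\pi$ equal to $\sigma_{ii}$ on $E_i$ is thus smooth. The tensor $\sigma-\pi I$ is the sum of three elements $\sigma^{(i)}\in\mathcal S$ with disjoint supports and $\sigma^{(i)}e_i=0$. Apply Lemma~\ref{planar} to each of them. \qed

\section{The perturbation step}\label{S5}
\begin{proposition}\label{main}
There is an absolute constant $C_0$ with the following property. Consider a state with velocity $U$, force $f$ and defect less than $\beta$, and let $\eta>0$. There is $r>0$ such that, for every $g\in H_*$ with $\|g-f\|<r$ and every $\delta>0$:
\begin{enumerate}[a)]
\item for every sufficiently small $\nu$ there is $u\in\mathcal V$ with
\[
\|F_\nu(u)-g\|<\delta,\qquad\|u-U\|\le C_0\sqrt\beta;
\]
\item there is a state with defect less than $\delta$, whose force $f'$ and velocity $U'$ satisfy
\[
\|f'-g\|<\delta,\qquad\|U'-U\|\le C_0\sqrt\beta,\qquad\|U'-U\|_{-2}<\eta .
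\]
\end{enumerate}
\end{proposition}

It is essential that $r$ does not depend on $\delta$. In the proof we first choose a small number $\phi$, and then $r$; both choices are specified in Step~5. Constants $C$ depend only on the given state, and constants $C_\phi$ also on $\phi$. All other parameters are chosen after $g$ and $\delta$, in their order of appearance, except that the pipe width $\omega$ is chosen after all the profiles of Step~3 and the number $\mu$ of Step~7. We write $o(1)$ for quantities that these later choices make as small as we wish.

\subsection{Pipes with a prescribed loss}
Parametrize each streamline proportionally to the travel time. Since $\dv W=0$, the Jacobian of $X$ then depends only on $\xi$. After a change of labels we may assume that $X$ preserves volume and that $W=q_0(\xi)\p_sX$. The labels $\xi=(y,z)$ now range over a compact set with negligible boundary. A field $u=u^j\p_jX$ is solenoidal if and only if $\p_ju^j=0$, and
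\begin{equation}\label{coord}
(u\cdot\nabla)u=(u^j\p_ju^k)\p_kX+u^ju^k\p_j\p_kX .
\end{equation}

\step1{Removing the stress from most streamlines.}
Lemma~\ref{korn} gives $\sigma\in\mathcal S$ such that $\Sigma_1=\Sigma+\sigma$ satisfies $\|P\dv\Sigma_1-g\|=o(1)$. Both $\|\sigma\|$ and the $L^2$ norm of $\dv\sigma$ on the tubes are at most $Cr$. Choose $\Sigma_0\in\mathcal S$ equal to $W\otimes W$ on the tubes, with $\|\Sigma-\Sigma_0\|_1<\beta$. Write $\Sigma-\Sigma_0=\sum a_e\,e\otimes e$, where $e$ runs over the six vectors $e_i$ and $e_i+e_j$, $i<j$.

Let $\rho_e\ge0$ be a mollification, at scale $n^{-3}$, of the uniform measure of mean one on the lines $n^{-1}\Z^3+\R e$. Solve $\Delta\varphi_e=1-\rho_e$ periodically. This is a two-dimensional problem, so $e\cdot\nabla\varphi_e=0$ and $\|\nabla\varphi_e\|\le Cn^{-1}\sqrt{\log n}$. Set
\[
R_1=\sum a_e\rho_e\,e\otimes e,\qquad R_2=\sum(e\cdot\nabla a_e)(e\otimes\nabla\varphi_e+\nabla\varphi_e\otimes e),
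\]
and $\Sigma_2=\Sigma_0+R_1+R_2+\sigma$. In $\dv(\Sigma_2-\Sigma_1)$ only terms of size $O(|\nabla\varphi_e|)$ remain. For large $n$ we get, with an absolute constant $C_2$,
\begin{equation}\label{struts}
\|\dv(\Sigma_2-\Sigma_1)\|+\|R_2\|=o(1),\qquad\|R_1\|_1\le C_2\beta .
\end{equation}
The support of $R_1$ is covered by $O(n^5)$ balls of radius $n^{-3}$. The labels of the streamlines that meet it therefore have measure $O(n^{-1})$.

Call a label \emph{good} if its streamline avoids $\supp R_1$ and satisfies $\int_0^1|\dv\sigma|\,ds<\sqrt r$. Good labels form an open set whose complement has measure at most $C\sqrt r$. For small $\omega$ with $1/\omega\in\mathbb N$, we fill the label sets, up to measure $C\sqrt r$, with non-overlapping squares of good labels
\[
\xi=\xi^0+\omega(Y,Z),\qquad -\phi<Y,Z<1+\phi .
\]
The union of the streamlines over one square is called a \emph{cell}. In a given cell we write $\gamma(s)=X(s,\xi^0)$, $m=|\gamma'|^2$ and $q_0=q_0(\xi^0)$.

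\step2{Shape and pressure of a pipe.}
Fix a smooth $h_0:\R\to[\frac12,1]$, equal to $1$ outside $(0,1)$, with minimum $\frac12$. Fix a non-zero smooth $0\le\chi_0\le1$ supported where $h_0'>0$ and $h_0<\frac34$. For a large integer $J$, a length $L\ll1/J$ and numbers $c_j\in[0,\frac14]$, define on $[j/J,(j+1)/J]$
\[
h=h_0\Big(\frac{s-j/J}L\Big),\qquad c=c_j\chi_0\Big(\frac{s-j/J}L\Big),\qquad \hat h=\frac h{1-c},\qquad q=\frac{q_0}h .
\]
Then $\frac12\le h\le\hat h\le1$, and $q'<0$ where $c\ne0$. The \emph{pipe} is the set $\Pi=\{0<Y<\hat h(s),\ 0<Z<1\}$. The stream will occupy $0<Y<h(s)$, and the rest of the pipe will be almost at rest. Put
\[
G(s)=(1-c)qq'\gamma'+q^2\gamma''.
\]
Along $\gamma$ we have, by the definition of $d$ in \eqref{drag},
\begin{equation}\label{head}
(\dv\Sigma_1-G)\cdot\gamma'=\Big(\tfrac12(q_0^2-q^2)m\Big)'+\frac d{q_0}+\dv\sigma\cdot\gamma'-c\,|qq'|\,m .
\end{equation}
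Choose the $c_j$ so that
\[
\int_{j/J}^{(j+1)/J}c\,|qq'|\,m\,ds=\alpha\int_{j/J}^{(j+1)/J}\frac d{q_0}\,ds,\qquad
\alpha=1+\frac{\int_0^1\dv\sigma\cdot\gamma'\,ds}{\int_0^1d/q_0\,ds}.
\]
Since $d$ has a positive minimum, $|\alpha-1|\le C\sqrt r\le\frac12$ for small $r$. The left-hand integral is at least $c_j/C$, uniformly in $L$. Hence $0<c_j\le C/J\le\frac14$.

The function \eqref{head} now has zero mean. Its primitive $p_0$ with $p_0(0)=0$ is periodic and equals $\frac12(q_0^2-q^2)m+O(\sqrt r+1/J)$. Define
\[
p(x)=p_0(s)+\big(\dv\Sigma_1(\gamma(s))-G(s)\big)\cdot(x-\gamma(s)),
\]
and multiply it by a cutoff supported in the cell and equal to $1$ on $\Pi$. In what follows $\sum$ denotes the sum over all cells. Since $q=q_0$ outside a set of length $JL=o(1)$,
\begin{equation}\label{press}
\nabla p=\dv\Sigma_1-G+O(\omega)\ \text{ on }\Pi,\qquad\Big\|\sum p\Big\|\le C\sqrt r+o(1).
\end{equation}

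\step3{The stream and its eddy stress.}
Let $T_0(s,Y)$ equal $c|qq'|Y$ for $0\le Y\le h$, and $(1-c)|qq'|(\hat h-Y)$ for $h\le Y\le\hat h$. It is Lipschitz and non-negative, it vanishes at $Y=0$ and $Y=\hat h$, and
\begin{equation}\label{tent}
qq'1_{\{Y<h\}}+\p_YT_0=(1-c)qq'\quad\text{on }\Pi .
\end{equation}
We choose the following profiles in the variables $(s,Y,Z)$.
\begin{enumerate}[1)]
\item A function $T=t^2$, with $t\in C_c^\infty(\Pi)$ and $\p_Y(T-T_0)=o(1)$ in $L^2$.
\item A small $\tau>0$ such that $Y>\tau$ on $\supp T$. A function $\zeta\in C_c^\infty(0,1)$ with $0\le\zeta\le1$, equal to $1$ on $[\tau,1-\tau]$ and non-increasing on $[\tau,\infty)$.
\item A function $T^\sharp\in C_c^\infty(\Pi)$ with $\p_Y(T^\sharp-T_0)=o(1)$ in $L^2$, and with $\p_YT^\sharp>0$ on the \emph{core} $\{(Y/h,Z)\in[\tau,1-\tau]^2\}$. Near the core, take $T_0$ plus a small positive multiple of $Y$.
\item A function $\Theta\in C_c^\infty(\Pi)$ equal to $-Y^2$ near $\supp T$, and a small number $\theta>0$.
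\end{enumerate}
The cell enters these requirements only through $(q_0,c_0,\dots,c_{J-1})$, which ranges in a compact set. Profiles chosen for one value also serve for nearby values. So finitely many profiles suffice, and their bounds are uniform in the cell and in $\omega$.

For a function $\psi(s,Y,Z)$, the field $v[\psi]=\psi_Y\p_sX-\omega\psi_s\p_yX$ is solenoidal. Let
\[
\psi=q_0\,\zeta(Z)\int_0^{Y/h}\zeta,\qquad v=v[\psi],\qquad
\mathcal E[T]=\omega T\,(\p_sX\otimes\p_yX+\p_yX\otimes\p_sX).
\]
The field $v$ has compact support in $\Pi$, and $Y/h$ and $Z$ are constant along it. By \eqref{coord},
\[
(v\cdot\nabla)v=\zeta(Y/h)^2\zeta(Z)^2(qq'\gamma'+q^2\gamma'')+O(\omega),\qquad
\dv\mathcal E[T]=\p_YT\,\gamma'+O(\omega).
\]
Compare their sum with $G$ by means of \eqref{tent}. Apart from the approximation errors, only the bounded term $q^2\gamma''$ is missing, on $\{h<Y<\hat h\}$. This set has relative measure at most $JL$. Hence, with $\mathcal P$ the union of the pipes,
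\begin{equation}\label{pipe}
\big\|\dv(v\otimes v+\mathcal E[T])-G\big\|_{L^2(\mathcal P)}=o(1).
\end{equation}
The same holds for $T^\sharp$.

The fields $v$ are bounded by $C$. They equal $U+O(\omega)$ on $\mathcal P$, outside a set of measure $C(JL+\tau)$. The part of the tubes not covered by $\mathcal P$ has measure at most $C(\phi+\sqrt r+JL)$. In particular,
\begin{equation}\label{close}
\Big\|\sum v-U\Big\|^2\le C(\phi+\sqrt r)+o(1).
\end{equation}
Set $S=\Sigma_2-\sum(v\otimes v+\mathcal E[T]+pI)$. On $\mathcal P$ we have $R_1=0$ and $\Sigma_0=U\otimes U$. Also $\|\Sigma_0-U\otimes U\|_1\le2\beta$. Together with \eqref{struts}, \eqref{press} and \eqref{pipe}, this gives
\begin{equation}\label{S}
\begin{gathered}
\|S\|_1\le(C_2+2)\beta+C(\phi+\sqrt r)+o(1),\\
\|S\|_{L^2(\mathcal P)}\le C\sqrt r+o(1),\qquad\|\dv S\|_{L^2(\mathcal P)}=o(1).
\end{gathered}
\end{equation}

\subsection{The flow between the pipes}
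\step4{Moving $S$ out of the pipes.}
In a cell $\mathcal C$, let $\Lambda=\mathcal C\setminus\overline\Pi$. We claim that there is a linear extension operator $\mathsf E:H^1(\Lambda)\to H^1(\mathcal C)$ with
\begin{equation}\label{ext}
\|\mathsf E\varphi\|_{L^2(\mathcal C)}\le C_\phi\|\varphi\|_{L^2(\Lambda)},\qquad
\|D\mathsf E\varphi\|_{L^2(\mathcal C)}\le C_\phi\|D\varphi\|_{L^2(\Lambda)} .
\end{equation}
Let $\mathcal C_j$ and $\Lambda_j$ be the parts of $\mathcal C$ and $\Lambda$ where $|s-j\omega|<\omega$. We may assume $\omega|\hat h'|\le1$. After dilation by $1/\omega$, these pairs are images of one fixed pair of Lipschitz domains under $C_\phi$-bi-Lipschitz maps. This provides extension operators $\mathsf E_j$ that are uniformly bounded in the rescaled $L^2$ and $H^1$ norms.

Let $r_j$ be the projection of $\varphi$ onto the rigid motions in $L^2(\Lambda_j)$. The Korn and Poincar\'e inequalities hold on bounded John domains, with scale-invariant constants that depend only on the John constant \cite{DRS}. Hence
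\[
\|\varphi-r_j\|_{L^2(\Lambda_j)}+\omega\|\nabla(\varphi-r_j)\|_{L^2(\Lambda_j)}\le C_\phi\,\omega\|D\varphi\|_{L^2(\Lambda_j)} .
\]
The set $\Lambda_j\cap\Lambda_{j+1}$ contains a ball of radius $\omega/C_\phi$. Therefore
\[
\|r_j-r_{j+1}\|_{L^2(\mathcal C_j)}\le C_\phi\,\omega\|D\varphi\|_{L^2(\Lambda_j\cup\Lambda_{j+1})}.
\]
With a partition of unity $\chi_j(s)$ at scale $\omega$, the operator $\mathsf E\varphi=\sum_j\chi_j\big(r_j+\mathsf E_j(\varphi-r_j)\big)$ satisfies \eqref{ext}.

By \eqref{ext} and the Riesz theorem, there is a symmetric $S'\in L^2(\Lambda)$ with $\|S'\|\le C_\phi\|S\|_{L^2(\Pi)}$ and
\[
\int_\Lambda S':D\varphi=\int_\Pi S:D\mathsf E\varphi\qquad\text{for all }\varphi\in H^1(\Lambda).
\]
Put $\tilde S=S1_{\Omega\setminus\mathcal P}+\sum S'$. For smooth $\varphi$ the field $\mathsf E\varphi-\varphi$ vanishes on $\Lambda$, so
\[
\int(\tilde S-S):D\varphi=-\sum\int_\Pi\dv S\cdot(\mathsf E\varphi-\varphi).
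\]
By \eqref{S} and \eqref{ext},
\[
\|\dv(\tilde S-S)\|=o(1),\qquad\|\tilde S\|_1\le(C_2+2)\beta+C\phi+C_\phi\sqrt r+o(1).
\]

\step5{Choice of $\phi$ and $r$.}
Choose $\phi$, and then $r$, so small that the last bound is less than $(C_2+3)\beta$ and the right-hand side of \eqref{close} is less than $\min(\beta,\eta^2/4)$. These choices do not involve $g$ or $\delta$.

The tensor $\tilde S$ vanishes on $\mathcal P$, while $v,T,T^\sharp,\Theta$ have compact support in $\mathcal P$. Mollify $\tilde S$ at a small scale and apply Proposition~\ref{static}. We obtain a tubular $u_*$, with support disjoint from those of $v,T,T^\sharp,\Theta$, such that
\begin{equation}\label{total}
\|u_*\|^2\le C_1(C_2+4)\beta,\qquad
\Big\|P\dv\Big(u_*\otimes u_*+\sum(v\otimes v+\mathcal E[T])\Big)-g\Big\|=o(1).
\end{equation}
Again the same holds for $T^\sharp$.

\subsection{End of the proof of Proposition~\ref{main}}
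\step6{Proof of b).}
Let $\Sigma'=u_*\otimes u_*+\sum(v\otimes v+\mathcal E[T^\sharp])$. The new tubes are of two kinds. The first are the cores, with $W=v$. On them \eqref{drag} holds, because
\[
v\cdot\dv\mathcal E[T^\sharp]=qm\,\p_YT^\sharp+O(\omega)>0 .
\]
The second are disjoint tubes carrying almost all of $\|u_*\|^2$. Subdivide their label squares finely, and take $W=\pm u_*$ with signs alternating in a checkerboard pattern. This does not change $W\otimes W$, and it makes the sum of these tube flows arbitrarily small in $\|\cdot\|_{-2}$.

On a tube of the second kind we have $d=0$. Extend $W$ smoothly with compact support, after lifting to $\R^3$ in the periodic case. The diagonal tensor with entries $\int_{-\infty}^{x_i}W_i\,dx_i$ has divergence $W$. Cut it off near the tube, away from the other tubes, and add a very small positive multiple of it to $\Sigma'$.

Now \eqref{drag} holds on all tubes, and the defect is $O(\tau)+o(1)=o(1)$. The remaining estimates follow from \eqref{close} and \eqref{total}.

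\step7{Proof of a).}
We replace the stress $\mathcal E[T]$ by a wave at the viscous scale. Put $\tilde\psi=\psi+\theta\Theta$ and $\tilde v=v[\tilde\psi]$. This changes $v$ and $(v\cdot\nabla)v$ by $O(\theta)$, uniformly in $\omega$. By the monotonicity of $\zeta$,
\[
B:=-\tilde\psi_{YY}\ge2\theta\quad\text{on }\supp T .
\]
For a large number $\mu$, let $\tilde\mu(s)=\mu|\nabla z|^2(\gamma(s))$ and
\[
a=t\sqrt{2B/\tilde\mu},\qquad A=t\sqrt{2\tilde\mu/B},\qquad b=\frac{aA_Y-Aa_Y}{8\tilde\mu}.
\]
With their derivatives in $(s,Y,Z)$, these functions are $O(\mu^{-1/2})$, $O(\mu^{1/2})$ and $O(\mu^{-1})$ respectively. Given $\nu$, put $\lambda=\sqrt{\mu/\nu}$, $\vartheta=\lambda z$ and
\[
\varphi^1=\lambda^{-1}\big(a\sin\vartheta+\tfrac12b\sin2\vartheta\big),\qquad\varphi^2=\lambda^{-1}\omega A\sin\vartheta .
\]
Let $w$ be the solenoidal field with components $(\p_z\varphi^1,\ \p_z\varphi^2,\ -\p_s\varphi^1-\p_y\varphi^2)$. Then
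\begin{gather*}
w^1=a\cos\vartheta+b\cos2\vartheta+O(\lambda^{-1}),\qquad w^2=\omega A\cos\vartheta+O(\lambda^{-1}),\\
\lambda w^3=-(a_s+A_Y)\sin\vartheta-\tfrac12b_s\sin2\vartheta .
\end{gather*}
We use \eqref{coord} to compute
\[
\mathcal N=(\tilde v\cdot\nabla)w+(w\cdot\nabla)\tilde v+(w\cdot\nabla)w-\nu\Delta w
\]
up to errors $O(\mu^{-1/2})+O_\mu(\omega)+O_{\mu,\omega}(\lambda^{-1})$. The second and third components of $\mathcal N$ are such errors. So are $(\tilde v\cdot\nabla)w$ and the terms containing second derivatives of $X$. What remains of the first component is
\[
(\tilde\mu a-AB)\cos\vartheta+Aa_Y\cos^2\vartheta+aA_Y\sin^2\vartheta+4\tilde\mu b\cos2\vartheta=\tfrac12(aA)_Y=\p_YT .
\]
Thus $\mathcal N=\dv\mathcal E[T]+o(1)$ uniformly, if $\mu$ is large, then $\omega$ is small, and then $\nu$ is small.

Set $u=u_*+\sum(\tilde v+w)\in\mathcal V$. The fields $u_*$ and $\tilde v$ do not depend on $\nu$, so their viscous terms vanish as $\nu\to0$. Also $\|\sum w\|=o(1)$. Now a) follows from \eqref{close} and \eqref{total}. \qed

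\section{Proof of Theorems~\ref{T1} and~\ref{T2}}\label{S6}
\subsection{The category argument}
\begin{proposition}\label{baire}
Consider a state with velocity $U$ and defect less than $\beta$. There is a ball of $H_*$, centered at its force, in which the following holds for a residual set of $f$: the set $\mathcal L(f)$ contains a point at distance at most $2C_0\sqrt\beta$ from $U$.
\end{proposition}
\begin{proof}
Let $\beta_n=4^{-n}\beta$. We construct generations of open balls. A ball of generation $n$ is centered at the force of a state with defect less than $\beta_n$, and its radius is admissible in Proposition~\ref{main}. Generation $0$ consists of one ball, attached to the given state.

Let $\mathcal B$ be a ball of generation $n$, whose state has velocity $U_n$, and let $\mathcal O\subset\mathcal B$ be non-empty and open. By Proposition~\ref{main}\,a) and Lemma~\ref{persist}, there are $\nu<2^{-n}$ and a non-empty open $\mathcal O'\subset\mathcal O$ such that every $f\in\mathcal O'$ has a steady solution of viscosity $\nu$ within $2C_0\sqrt{\beta_n}$ of $U_n$. By Proposition~\ref{main}\,b), there is a state with force in $\mathcal O'$, defect less than $\beta_{n+1}$, and velocity within $C_0\sqrt{\beta_n}$ of $U_n$. Any admissible ball about its force which lies in $\mathcal O'$ is a candidate for generation $n+1$.

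In each $\mathcal B$ select a maximal disjoint family of candidates. Since $\mathcal O$ was arbitrary, its union is dense in $\mathcal B$. So the union of each generation is open and dense in the initial ball. A force that belongs to every generation determines a unique nested chain of balls. Along this chain the velocities $U_n$ form a Cauchy sequence, and the steady solutions converge strongly to the same limit.
\end{proof}

\subsection{States with a given mean flow}
\begin{lemma}\label{init}
Let $f_0=P\dv\Sigma_0$ with $\Sigma_0\in\mathcal S$. Let $U\in\mathcal V$ satisfy $(f_0,U)>0$, and let $\eta>0$. There are $r,M>0$ such that a dense set of $g$ in the ball $\|g-f_0\|<r$ of $H_*$ has the following property. There is a sequence of states with force $g$, whose velocity norms and defects are less than $M$, and whose velocities converge weakly to a point within $\eta$ of $U$.
\end{lemma}
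\begin{proof}
\step1{Tubes with positive circulation.}
Let $O\Subset\Omega$ be a connected open set containing $\supp U$; on the torus take $O=\T^3$. Consider the currents $\varphi\mapsto\alpha\oint_\gamma\varphi\cdot dl$, where $\alpha>0$ and $\gamma$ is a smooth embedded closed curve in $O$, contractible in the periodic case.

Their closure in $H^{-2}$ is a vector space. Indeed, two curves, each run many times, can be joined by a path run back and forth, and the result can be perturbed into an embedded curve. A field in $H^2$ that annihilates these currents is a gradient in $O$, up to a constant on $\T^3$, so it annihilates $U$. By the Hahn--Banach theorem, $U$ lies in the closure. Thickening the curves, we find single tube flows $W_n\to U$ in $H^{-2}$.

Fix a mollifier $\varrho\ge0$ with support so small that $\|\varrho*U-U\|<\eta/2$, and that $O+a\Subset\Omega$ and $(\dv\Sigma_0,U(\cdot-a))>0$ for all $a\in\supp\varrho$. For large $n$ we have $\|\varrho*W_n-U\|<\eta/2$. If the tubes are thin enough, $\dv\Sigma_0$ also has positive circulation on every streamline of every translate $W_n(\cdot-a)$. A Riemann sum for $\varrho*W_n$ gives tube flows $U_1,\dots,U_m$ with positive circulations and $\|\sum U_i-U\|<\eta/2$. These tubes may overlap.

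\step2{Changing the force.}
By Lemma~\ref{korn}, a dense set of $g$ in the ball has the form $P\hat g$, with $\hat g=\dv(\Sigma_0+\sigma)$. Here $\|\sigma\|$ and the $L^2$ norm of $\dv\sigma$ on the tubes are at most $Cr$. Discard labels of measure at most $C\sqrt r$, as in Step~1 of Sec.~\ref{S5}. For small $r$, each $U_i$ becomes a finite sum of disjoint tube flows on whose streamlines
\[
\oint\hat g\cdot dl>0,\qquad\oint|\hat g|\,|dl|\le C,
\]
and still $\|\sum U_i-U\|\le\eta$. Here and below $C$ does not depend on $g$.

\step3{Separating the tubes.}
Take open intervals $I_1,\dots,I_m$ with disjoint closures in $\T$. Let $\phi_i:\R\to\R$ be smooth, with $\phi_i(t+1)=\phi_i(t)+1$, with $\phi_i'>0$ on $I_i$, and with integer values off $I_i$. For $1/\ell\in\mathbb N$ define
\[
\Psi_i(x)=\ell\,\big(\phi_i(x_1/\ell),\phi_i(x_2/\ell),\phi_i(x_3/\ell)\big).
\]
Let $\tilde U_i$ be the field whose flux form is the pull-back by $\Psi_i$ of that of $U_i$. Its first component is $\phi_i'(x_2/\ell)\phi_i'(x_3/\ell)\,(U_i)_1\circ\Psi_i$, and the others are analogous. So $|\tilde U_i|\le C$. On $\supp\tilde U_i$, at least two coordinates of $x/\ell$ lie in $\overline{I_i}$. The supports of the $\tilde U_i$ are therefore disjoint.

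For an open set of labels of full measure, the streamline $\gamma$ of $U_i$ avoids the lines of the grid $\ell\Z^3$ and crosses its planes transversally. Then $\Psi_i$ is transversal to $\gamma$, and $\Psi_i^{-1}(\gamma)$ is a single closed streamline of $\tilde U_i$, interior to a tube.

The integral of the lengths of these curves with respect to the flux is at most $\|\tilde U_i\|_1\le C$. After discarding a flux $O(\ell^{1/2})$, we retain finitely many disjoint tubes whose streamlines have length at most $\ell^{-1/2}$. Since $|\Psi_i(x)-x|\le C\ell$, Stokes' formula shows that the integrals of a smooth field over a retained arc and over its image differ by $O(\ell^{1/2})$. Consequently the sum of the retained tube flows converges weakly to $\sum U_i$ as $\ell\to0$. For small $\ell$, the circulations of $\hat g$ on them are positive, and its integrals over arcs are bounded by $C$.

\step4{The pressure.}
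On each retained tube set
\[
p=\tfrac12|W|^2-\int_0^s\hat g\cdot\p_sX\,ds'+s\oint\hat g\cdot dl .
\]
This function is smooth, periodic in $s$ and bounded by $C$. It satisfies
\[
W\cdot\big(\hat g+\nabla p-(W\cdot\nabla)W\big)>0 .
\]
Extend it to $p\in C_c^\infty(\Omega)$ with $|p|\le C$. The retained tubes and $\Sigma_0+\sigma+pI$ form the required state.
\end{proof}

\subsection{Conclusion and ensemble averages}
Fix $U\in\mathcal V$ and $\eta>0$, and let $K$ be the closed ball of $H$ with center $U$ and radius $\eta$. Consider the following property of $f\in H_*$:
\begin{equation}\label{prop}
\text{some sequence in $\mathcal L(f)$ converges weakly to a point of $K$.}
\end{equation}
Let $f_0,r,M$ be as in Lemma~\ref{init}, let $\mathcal B$ be the ball $\|f-f_0\|<r$, and put $M'=M+C_0\sqrt M+1$. Let $\mathcal G_k$ be the set of $f\in\mathcal B$ for which $\mathcal L(f)$ contains a point of norm at most $M'$ whose $\|\cdot\|_{-2}$-distance from $K$ is less than $1/k$.

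Take $g$ in the dense set of Lemma~\ref{init}, and a state far along its sequence. Proposition~\ref{main}\,b) replaces it by a state with arbitrarily small defect and with force arbitrarily close to $g$. The velocity changes by at most $C_0\sqrt M$ in norm, and arbitrarily little in $\|\cdot\|_{-2}$. By Proposition~\ref{baire}, $\mathcal G_k$ is residual in some ball arbitrarily close to $g$. Hence $\mathcal G_k$ is residual in $\mathcal B$. By weak compactness, \eqref{prop} holds on $\bigcap_k\mathcal G_k$.

By Lemma~\ref{korn}, the admissible centers $f_0$ are dense in $\{f\in H_*:(f,U)>0\}$. Since $H_*$ is separable, the set of $f$ for which either $(f,U)\le0$ or \eqref{prop} holds is residual in $H_*$. Let $\mathcal G$ be the intersection of these sets, for $U$ in a countable subset of $\mathcal V$ dense in $H$ and for $1/\eta\in\mathbb N$, with the point $0$ removed.

\begin{proof}[Proof of Theorem~\ref{T2}]
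Let $f\in\mathcal G$. By \eqref{diss}, $\mathcal M(f)$ is contained in the half-space $\{(f,U)\ge0\}$. By \eqref{prop}, the weak limits of sequences in $\mathcal L(f)$ are dense in it. This proves i).

For such a limit $U$, a diagonal choice gives steady solutions $u_n\rightharpoonup U$ with $\nu_n\to0$. Thus $U\in\mathcal M(f)$, and \eqref{en} gives ii).

By the Banach--Saks theorem, after passing to a subsequence, the arithmetic means converge strongly. We may also assume that $(u_n-U)\otimes(u_n-U)$ converges weakly-$*$ to a measure $R\ge0$. Passing to the limit in the equations gives iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Since $f\ne0$, Theorem~\ref{T2} provides a sequence $U_k\in\mathcal L(f)$ whose weak limit $U_\infty$ satisfies $(f,U_\infty)\in(a,b)$. For large $k$, also $(f,U_k)\in(a,b)$. Take $U=U_k$, and use the definition of $\mathcal L(f)$ together with \eqref{en}.
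\end{proof}

\end{document}
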